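# Highest weight theory and Kazhdan–Lusztig characters for quantum symmetric pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct Verma modules for the quantum symmetric pair coideal subalgebras of every finite type. For all nonresonant highest weights we prove a Kazhdan–Lusztig formula for the characters of their simple quotients. A subquotient replaces the Cartan subalgebra, and the center controls the highest weights.

## Introduction

Let $\theta$ be an involution of a complex simple Lie algebra $\mathfrak g$, with fixed subalgebra $\mathfrak k$. The quantum analog of $U(\mathfrak k)$ is Letzter's coideal subalgebra $B$ of the quantized enveloping algebra $U$. Kolb and Letzter [KL] proved that the center $Z$ of $B$ is a polynomial ring in $\operatorname{rank}\mathfrak k$ variables. They intended this as the start of a uniform representation theory, and they noted the main obstacle: $B$ has no evident Cartan subalgebra.

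Letzter later constructed commutative subalgebras specializing to Cartan subalgebras of $\mathfrak k$ [Le3]. Highest weight theories have been developed for particular pairs: type AI [IK, We], type AII [Mo], type AIII [AKR, SW, Wa, A3] and type DII [KS]. Watanabe [Wt] gave a common framework and carried it out in several classical types. These works are mainly concerned with finite-dimensional modules. We know of no published construction of Verma modules in all types, and of no general formula for the characters of their simple quotients.

This paper provides both. We use a commutative subalgebra of $B$ that quantizes a toral subalgebra $\mathfrak s\subseteq\mathfrak k$. Usually $\mathfrak s$ is smaller than a Cartan subalgebra, but it can always be chosen to contain regular elements. This suffices to define highest weight vectors. The algebra acting on them is a subquotient $C$ of a localization of $B$.

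**Theorem:** *Let $(\mathfrak g,\mathfrak k)$ be any symmetric pair with $\mathfrak g$ simple.*

1. *The algebra $C$ is a polynomial ring over a localized Laurent polynomial ring, and has dimension $\operatorname{rank}\mathfrak k$. Its characters $\chi$ parametrize Verma modules $M(\chi)$ for $B$. These have the $\mathfrak s$-characters of Verma modules for $\mathfrak k$, and each has a unique simple quotient $L(\chi)$.*
2. *If $\chi$ is nonresonant, its central character determines a Weyl group $W_\Lambda$. The composition factors of $M(\chi)$ are indexed by a $W_\Lambda$-orbit, and their multiplicities are the values at $1$ of Kazhdan–Lusztig polynomials of $W_\Lambda$.*

Precise statements are Theorems 3.2 and 6.3. Nonresonance excludes a countable union of proper closed subsets. It holds for all $B$-constituents of finite-dimensional $U$-modules, and it excludes nothing in types AII, DII and EIV. We do not treat resonant weights, such as those of the nonclassical modules of [IK]. The parameter $q$ is transcendental throughout.

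Several ideas come from elsewhere. Wenzl [We] built Verma modules in type AI from commuting generators. Cartan subquotients appear for finite $W$-algebras in [BGK]. Proposition 2.4 is a form of the vertex–IRF transformation [St]. Our use of partial traces follows Bernstein [Be], and the last section adapts the moment graph method of Braden–MacPherson [BM] and Fiebig [Fi].

The paper has six sections. Section 1 collects known results and derives a trace formula for $Z$. Section 2 introduces weight modules, and Section 3 constructs Verma modules. In Section 4 the trace formula is used to parametrize highest weights by a torus. Section 5 studies deformed projective modules, and Section 6 proves the character formula. An appendix lists the notation.

## 1. Preliminaries

**1.1 Symmetric pairs.** Let $\mathfrak h\subset\mathfrak g$ be a Cartan subalgebra, with roots $\Phi$, simple roots $\alpha_i$ ($i\in I$), weight lattice $P$, root lattice $Q$ and Weyl group $W$. The invariant form identifies Cartan subalgebras with their duals. We take $\theta$ maximally split, with Satake diagram $(X,\tau)$, so that it acts on $\mathfrak h^*$ by $\Theta=-w_X\tau$. Let $K$ be its fixed group in the simply connected group of $\mathfrak g$, and put $r=\operatorname{rank}\mathfrak k$. A root $\beta$ is *real* if $\Theta\beta=-\beta$. A node $j$ is *split* if $\alpha_j$ is real. Split nodes have no neighbor in $X$.

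Let $\sigma$ be the diagram automorphism $-w_0\tau$, and put $\mathsf W=W^\sigma$. A Cartan subalgebra $\mathfrak c$ of $\mathfrak k$ lies in a Cartan subalgebra of $\mathfrak g$ on which $\theta$ acts as $\sigma$. This identifies $\mathfrak c$ with $\mathfrak h^\sigma$. Let $\mathsf P,\mathsf Q\subset\mathfrak c^*$ be the images of $P,Q$. Then $\mathsf P$ is the weight lattice of $K$.

With one exception, $\mathsf P$ and $\mathsf Q$ are the weight and root lattices of a root system with Weyl group $\mathsf W$. The exception is $(\mathfrak{sl}_{2n+1},\mathfrak{so}_{2n+1})$, where $\mathsf P=\mathsf Q=\mathbb Z^n$ and $\mathsf W$ has type $B_n$.

**1.2 Quantum symmetric pairs.** Let $\mathbb K$ be the algebraic closure of $\mathbb C((h))$, and put $q=e^h$. As $\mathbb K$ is abstractly isomorphic to $\mathbb C$, the results also hold for transcendental $q\in\mathbb C$. Let $U$ be the simply connected quantized enveloping algebra, with generators $E_i,F_i,K_\lambda$ ($\lambda\in P$) and coproduct
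$$\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad \Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i .$$

The letter $V$ always denotes a finite-dimensional $U$-module of type 1. We write $\operatorname{wt}V\subset\mathsf P$ for the set of $\mathfrak c$-weights of its classical limit, and $m_V(\mu)$ for their multiplicities. For $\kappa\in\mathsf P$, let $V^\kappa$ be a simple module with extremal $\mathfrak c$-weight $\kappa$. Its weights lie in the convex hull of $\mathsf W\kappa$.

Let $\mathcal M^+$ be generated by the $E_i$ with $i\in X$. Let $U^0_\Theta$ be spanned by the $K_\lambda$ with $\Theta\lambda=\lambda$. The right coideal subalgebra $B$ is generated by $\mathcal M^+$, $U^0_\Theta$ and
$$B_i=F_i\quad(i\in X),\qquad B_i=F_i+c_iT_{w_X}(E_{\tau i})K_i^{-1}\quad(i\notin X).$$
We use standard parameters. Each $c_i$ is a signed rational power of $q$, chosen so that $B$ specializes to $U(\mathfrak k)$ and has a universal K-matrix [BK, Ko2]. For split $j$ we take $c_j=q_j^{-1}$, where $q_j=q^{(\alpha_j,\alpha_j)/2}$.

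If a set of monomials in the $F_i$ is a basis of $U^-$, then the same monomials in the $B_i$ are a basis of $B$ over $\mathcal M^+U^0_\Theta$ [Ko1, Proposition 6.2].

**1.3 Finite-dimensional modules.** Let $\mathsf P^+$ be the set of dominant weights of $K$ for some positive system. The following is essentially known; compare [Le1, DNTY].

**Lemma 1.3.** *There are simple $B$-modules $S_\nu$, $\nu\in\mathsf P^+$, defined over $\mathbb C[[h]]$, whose reductions modulo $h$ are the simple $K$-modules. The modules $V$ and $S_\nu\otimes V$ are direct sums of these, with the classical multiplicities. A nonzero $f\in Z$ acts nontrivially on $S_\nu$ for all $\nu$ outside a proper Zariski closed set.*

**Proof:** We have $\operatorname{Hom}_B(V,V')\cong(V'\otimes V^*)^B$. By Letzter's description of spherical modules [Le2, Theorem 3.4], this space has the classical dimension. So the $B$-endomorphisms of the $\mathbb C[[h]]$-form of $V$ reduce onto the $K$-endomorphisms of its classical limit. Lifting idempotents splits $V$ into summands with simple reductions. Such summands are absolutely simple and are determined by their reductions. Every simple $K$-module occurs in some $V$, and $S_\nu\otimes V$ is a summand of a $U$-module. This proves the first two claims.

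Choose the monomial basis in 1.2 so that it specializes to a basis. Then the leading coefficient of $f$ in $h$ is a nonzero central element of $U(\mathfrak k)$. It acts by a nonzero polynomial in $\nu$. $\blacksquare$

**1.4 The center.** Let $T=\operatorname{Hom}(P^\sigma,\mathbb K^\times)$, a torus of dimension $r$. For $\mu\in\mathsf P$ let $q^{2\mu}\in T$ be the point $\lambda\mapsto q^{2(\lambda,\mu)}$. Put
$$\delta=\sum_{w\in\mathsf W}\operatorname{sgn}(w)e^{w\rho}.$$
This is the Weyl denominator of a root system with weight lattice $P^\sigma$ and Weyl group $\mathsf W$. It vanishes exactly at the points of $T$ fixed by a reflection.

**Proposition 1.4.** *There is an isomorphism $Z\cong\mathbb K[T]^{\mathsf W}$ with the following property. For $f\in Z$ and any $B$-module $N$, the partial quantum trace over $V$ of the action of $f$ on $N\otimes V$ is the action on $N$ of*
$$t\longmapsto\sum_\mu m_V(\mu)\,\frac{\delta(tq^{2\mu})}{\delta(t)}\,f(tq^{2\mu}).\tag{1}$$

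**Proof:** By [Ko2, Theorem II], $Z$ has a basis $b_\lambda$ indexed by the $\sigma$-invariant dominant weights. Up to a ribbon scalar, $b_\lambda$ is the partial quantum trace of the K-matrix $e_{N,V'}$, where $V'$ has highest weight $\lambda$. The $b_\lambda$ multiply like the twining characters of these modules. By Jantzen's formula [Ja], the twining characters are $\delta^{-1}\sum_w\operatorname{sgn}(w)e^{w(\lambda+\rho)}$. This gives the isomorphism.

With $c$ the braiding, the K-matrix satisfies [Ko2, Theorem I]
$$e_{N\otimes V,V'}=(1\otimes c_{V',V})(e_{N,V'}\otimes1)(1\otimes c_{V,V'}).$$
Take the partial trace over $V\otimes V'$ and use cyclicity. The result is $b_\lambda$ times the scalar by which the partial trace over $V$ of $c_{V,V'}c_{V',V}$ acts on $V'$. By Drinfeld's formula [Dr], this scalar is $\sum_\mu m_V(\mu)q^{\pm2(\lambda+\rho,\mu)}$, with a sign depending only on conventions. Composing the isomorphism with $t\mapsto t^{-1}$ if necessary, we may take the sign to be $+$. The operator (1) has the same eigenvalue on the twining character. $\blacksquare$

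From now on, central characters are $\mathsf W$-orbits in $T$.

## 2. Weight modules

**2.1 A torus with regular elements.** For a set $J$ of pairwise orthogonal split nodes, let $\Phi^\perp$ be the set of real roots orthogonal to all $\alpha_j$, $j\in J$. We choose $J$ so that $\Phi^\perp$ has type $A_1^m$ for some $m\ge0$. The table, in Bourbaki's numbering, shows that this is possible.

| Pair | Real roots | $J$ |
|---|---|---|
| AII, DII, EIV | none | $\emptyset$ |
| AIII, AIV, BII, CII, DIII, EIII, EVII, FII | $A_1^m$ | $\emptyset$ |
| AI, CI, BI, DI | classical type | $\{\varepsilon_1-\varepsilon_2,\ \varepsilon_3-\varepsilon_4,\dots\}$ |
| EII, EVI, EIX | $D_4$ | one split node |
| EI, EV | $E_6$, $E_7$ | $\{2,3,5\}$ |
| EVIII | $E_8$ | $\{2,3,5,7\}$ |
| FI | $F_4$ | $\{1,4\}$ |
| G | $G_2$ | $\{1\}$ |

In the third row, take all roots of the indicated form that are real.

Let $\mathfrak s\subseteq\mathfrak k$ be spanned by $\mathfrak h^\Theta$ and the elements $e_j+f_j$, $j\in J$. A Cayley transform identifies $\mathfrak s$ with the span of $\mathfrak h^\Theta$ and the coroots $h_j$. We use it to restrict weights of $\mathfrak h$ to $\mathfrak s$. The roots restricting to zero are those in $\Phi^\perp$.

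**Lemma 2.1.** *The centralizer of $\mathfrak s$ in $\mathfrak k$ is a Cartan subalgebra, and $r=\dim\mathfrak s+m$.*

**Proof:** The centralizer of $\mathfrak s$ in $\mathfrak g$ is a $\theta$-stable Levi subalgebra of type $A_1^m$. It has the Cartan subalgebra $\mathfrak s\oplus\{a\in\mathfrak h^{-\Theta}\mid\alpha_j(a)=0,\ j\in J\}$, and its roots vanish on $\mathfrak s$. So $\theta$ is split on each $\mathfrak{sl}_2$ factor, and the fixed subalgebra is $\mathfrak s\oplus\mathfrak{so}_2^m$. $\blacksquare$

We take $\mathfrak c$ to be this centralizer. Let $\Xi$ be the image of $\mathsf P$ in $\mathfrak s^*$. Fix a real $\xi\in\mathfrak s$ that separates the points of $\Xi$ and is positive on $\alpha_i$ for $i\in X\cup J$. We order $\Xi$ by the value at $\xi$, which we call the *degree*. By the lemma, $\xi$ defines a positive system $\Phi_K^+$ for $K$. Define $p(\beta)$ by
$$\sum_\beta p(\beta)e^{-\beta}=\prod_{\alpha\in\Phi_K^+}(1-e^{-\alpha|_{\mathfrak s}})^{-1}.$$

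Taking lowest components in $\mathfrak g$ shows that, as an $\mathfrak s$-module, $\mathfrak k$ is the sum of $\mathfrak s$, the positive root spaces of $X$, and the $\mathfrak g_{-\beta}$ with $\beta\in\Phi^+\setminus\{\alpha_j\}_{j\in J}$. Hence
$$\prod_{\beta\in\Phi^+,\ \beta(\xi)>0}(1-e^{-\beta|_{\mathfrak s}})^{-1}=\prod_{j\in J}(1-e^{-\alpha_j})^{-1}\sum_\beta p(\beta)e^{-\beta}.\tag{2}$$

**2.2 Weights.** Let $\Gamma$ be the commutative algebra generated by $U^0_\Theta$ and the $B_j$, $j\in J$. Let $\mathcal O$ be the localization of $U^0_\Theta[z_j^{\pm1}\mid j\in J]$ at the elements $z_j^2+q_j^n$, $n\in\mathbb Z$. A point of $\operatorname{Spec}\mathcal O$ is denoted by $z$. An element $\beta\in\Xi$ acts by the translation $z\mapsto zq^\beta$, which multiplies $K_\lambda$ by $q^{(\lambda,\beta)}$ and $z_j$ by $q^{(\alpha_j,\beta)}$.

We map $\Gamma$ to $\mathcal O$ by $K_\lambda\mapsto K_\lambda$ and $B_j\mapsto[z_j]$, where $[z_j]=(z_j-z_j^{-1})/(q_j-q_j^{-1})$. The localization ensures that distinct translates of this map remain distinct at every point.

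Let $A$ be a commutative $\mathcal O$-algebra. A *weight module* over $A$ is a $B\otimes A$-module $N=\bigoplus_{\beta\in\Xi}N_\beta$ such that $\Gamma$ acts on $N_\beta$ through $zq^\beta$.

Tensor a vector of weight $z$ with the two-dimensional module of the $j$-th copy of $U_q(\mathfrak{sl}_2)$. Then $B_j$ acts by
$$\begin{pmatrix}q_j^{-1}[z_j]&1\\1&q_j[z_j]\end{pmatrix},\tag{3}$$
which has eigenvalues $[z_jq_j^{\pm1}]$. Hence $N\otimes V$ is again a weight module, and its character is the product of the characters. In particular the $S_\nu$ are weight modules at $z=1$, with the classical characters.

**2.3 A filtration.** Let $U_J$ be generated by $E_j,F_j,K_j^{\pm1}$ for $j\in J$. Filter $U$ by giving degree $0$ to $U_J$ and all $K_\lambda$. For $i\notin J$, give $E_i$ degree $1$, and give $F_i$ a degree so large that it is the leading term of $B_i$. In $\operatorname{gr}U$ the elements $E_i$ and $F_i$ commute for $i\notin J$.

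The algebra $U_J$ acts on $\operatorname{gr}U$ by $u\cdot x=\sum u_{(2)}xS^{-1}(u_{(1)})$. Let $\mathcal N$ be the subalgebra generated by $\mathcal M^+$ and the spaces $U_J\cdot F_i$, $i\notin J$. It is a locally finite $U_J$-module, and multiplication identifies $\mathcal N\otimes U_J^-$ with $U^-\otimes\mathcal M^+$. Consider the subalgebras $\mathcal N\Gamma$ and $D=\mathcal NU_JU^0_\Theta$ of $\operatorname{gr}U$. Both are smash products, with the commutation rule
$$ux=\sum(u_{(2)}\cdot x)\,u_{(1)}.\tag{4}$$
The leading terms of the basis of $B$ in 1.2 form a basis of $\mathcal N\Gamma$. Hence $\operatorname{gr}B=\mathcal N\Gamma$.

If $N$ is a filtered $B$-module, we filter $N\otimes V$ by placing $V$ in degree $0$. Then $\operatorname{gr}B$ acts on $\operatorname{gr}N\otimes V$ through
$$F_i\mapsto F_i\otimes K_i^{-1},\qquad E_i\mapsto E_i\otimes1\qquad(i\notin J),\tag{5}$$
and through $\Delta$ on $\Gamma$. The same formulas define tensor products of $D$-modules with $V$.

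**2.4 Passing to a parabolic subalgebra.** Let $Y_\beta$ be the Verma module over $U_JU^0_\Theta\otimes\mathcal O$ on whose highest weight vector $K_j$ acts by $\sqrt{-1}\,q_j^{-1}z_jq^{(\alpha_j,\beta)}$ and $U^0_\Theta$ acts through $zq^\beta$.

**Proposition 2.4.** *The assignment $\bigoplus N_\beta\mapsto\bigoplus Y_\beta\otimes_{\mathcal O}N_\beta$ extends to an exact equivalence between weight modules over $\operatorname{gr}B$ and $D$-modules of this form. It commutes with tensoring by $V$.*

**Proof:** We first compare the two families as module categories over the finite-dimensional $U_J$-modules. It suffices to treat one node $j$, which we drop from the notation. Let $V_1$ be the two-dimensional module.

In either family we have objects $o_n$, $n\in\mathbb Z$, with no maps between distinct objects, with $\operatorname{End}o_n=\mathcal O$, and with $o_n\otimes V_1\cong o_{n+1}\oplus o_{n-1}$. In either family, the partial quantum trace of the projection onto $o_{n+1}$ is
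$$\frac{zq^{n+1}+z^{-1}q^{-n-1}}{zq^n+z^{-1}q^{-n}}.$$
For $\Gamma$ this follows from (3). For Verma modules it is the usual ratio of quantum dimensions.

Finite-dimensional $U_q(\mathfrak{sl}_2)$-modules form the idempotent completion of the Temperley–Lieb category. So a module category as above is specified by the two pairings between $\operatorname{Hom}(o_{n+1},o_n\otimes V_1)$ and $\operatorname{Hom}(o_n,o_{n+1}\otimes V_1)$, for each $n$ [EO]. These are free modules of rank one. Up to a change of bases only the ratio of the two pairings matters, and the displayed trace determines it. The two module categories are therefore equivalent.

By (4), a $\operatorname{gr}B$-module structure on $N$ is a $\Gamma$-linear map $N\otimes\mathcal N\to N$ satisfying unit and associativity laws. These laws involve only morphisms of $U_J$-modules. The same description holds for $D$, so the equivalence extends to modules.

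Finally, (5) defines a coaction $x\mapsto x_{(0)}\otimes x_{(1)}$ on $\mathcal N$. The action on $N\otimes V$ is obtained from the action on $N$ and the $U_J$-linear map $v\otimes x\mapsto x_{(0)}\otimes x_{(1)}v$. So it is respected as well. $\blacksquare$

## 3. Verma modules

**3.1 The universal Verma module.** By (4), $B\otimes_\Gamma\mathcal O$ is a direct sum of generalized weight spaces. Let $\mathbf M$ be its largest quotient that is a weight module without positive weights. Put
$$C=\mathbf M_0=\operatorname{End}_{B\otimes\mathcal O}(\mathbf M)^{\mathrm{op}}.$$
The algebra $C$ contains the images of $\mathcal O$ and $Z$. It acts on the top weight space of any weight module. A *highest weight* is a homomorphism $\chi\colon C\to A$ to a commutative algebra, and its *Verma module* is $M(\chi)=\mathbf M\otimes_CA$.

Define $\mathbf M^0$ in the same way for $\operatorname{gr}B$. Then $\operatorname{gr}\mathbf M$ is a quotient of $\mathbf M^0$.

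Choose a convex order on $\Phi^+$ along which $\beta(\xi)/\operatorname{ht}\beta$ is monotone. The PBW theorem and the Levendorskii–Soibelman relations give
$$U^-=N_<\otimes N_0\otimes N_>,$$
where the factors are the subalgebras generated by the root vectors of negative, zero and positive degree. The algebra $N_0$ has $m$ root vectors.

**Lemma 3.1.** *Under Proposition 2.4, $\mathbf M^0$ corresponds to $N_<\otimes N_0\otimes\mathcal O$. Its weight space $\mathbf M^0_{-\beta}$ is a graded projective right $N_0\otimes\mathcal O$-module of rank $p(\beta)$.*

**Proof:** The corresponding $D$-module is the quotient of the module induced from $Y_0$ by the submodule generated by all vectors of positive degree. The generators of $\mathcal M^+$ have positive degree and commute with $U^-$, so they act by zero. What remains is $U^-\otimes\mathcal O$ modulo the left ideal generated by elements of positive degree, which is stable under the $E_j$. This ideal is spanned by the PBW monomials with nontrivial $N_>$-factor. This proves the first claim.

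The multiplicity space of $Y_{-\beta}$ is a graded direct summand of a weight space of $N_<\otimes N_0\otimes\mathcal O$. Its rank is given by (2). $\blacksquare$

**3.2 The Cartan subquotient.** The top weight space of $S_\nu$ is one-dimensional, so it gives a highest weight $\chi_\nu\colon C\to\mathbb K$.

Fix an ultrafilter on $\mathsf P^+$ containing the complement of every proper Zariski closed subset. "Almost all $\nu$" refers to this ultrafilter. Let $\mathbb F$ be the corresponding ultrapower of $\mathbb K$, an algebraically closed field. For $\mu\in\mathsf P$, the family $(\chi_{\nu+\mu})_\nu$ defines a homomorphism
$$\chi^\mu\colon C\to\mathbb F.$$

**Theorem 3.2.** *The algebra $C$ is a polynomial ring $\mathcal O[y_1,\dots,y_m]$. Each $\chi^\mu$ is injective, and $C$ is algebraic over $Z$. The $C$-module $\mathbf M_{-\beta}$ is projective of rank $p(\beta)$.*

**Proof:** By Lemma 3.1, $C$ is spanned over $\mathcal O$ by the ordered monomials in lifts $y_1,\dots,y_m$ of the root vectors of $N_0$. By Lemma 1.3, $\chi^\mu$ is injective on $Z$. So $\chi^\mu(C)$ has transcendence degree at least $r=\dim\mathfrak s+m$. This forces $\chi^\mu$ to be injective on $\mathcal O$, and the $\chi^\mu(y_i)$ to be algebraically independent over its image. The first two assertions follow.

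By Lemma 3.1, $\mathbf M_{-\beta}$ is generated by $p(\beta)$ elements locally on $\operatorname{Spec}\mathcal O$. For almost all $\nu$, the quotient $S_\nu$ of $M(\chi_\nu)$ has a weight space of dimension $p(\beta)$ at depth $\beta$. So the generic rank of $\mathbf M_{-\beta}$ is at least $p(\beta)$, and the local generators are bases. $\blacksquare$

Over a field, $M(\chi)$ thus has the classical character and a unique simple quotient $L(\chi)$. Moreover, $\operatorname{gr}M(\chi)$ corresponds to the $D$-module $N_<\otimes A$. On its generator, the augmentation ideals of $N_0$ and $N_>$ act by zero.

**3.3 Submodules of Verma modules.**

**Proposition 3.3.** *Over a field, no proper quotient of a Verma module has a subquotient isomorphic to a Verma module.*

**Proof:** For a weight module $N$, let $n(N,a)$ be the sum of the coefficients of degree at least $-a$ in $\operatorname{ch}N\cdot\prod_j(1-e^{-\alpha_j})^{-1}$. By (2), every Verma module has $n(N,a)\sim ca^d$ as $a\to\infty$, with the same $c>0$ and $d$.

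Let $S\neq0$ be a submodule of $M(\chi)$. Then $\operatorname{gr}S$ corresponds to a nonzero $D$-submodule of $N_<$. As $N_<$ is a domain, this contains a free $N_<$-module. Hence $n(S,a)\sim ca^d$, and so $n(M(\chi)/S,a)=o(a^d)$. $\blacksquare$

**3.4 Tensor products.** For a weight module $N$, let $N^{\ge\beta}$ and $N^{>\beta}$ be the submodules generated by the weight spaces in the indicated range. We call $N^{\ge\beta}/N^{>\beta}$ the *layer* of $N$ at $\beta$.

**Proposition 3.4.** *The layer of $\mathbf M\otimes V$ at $\beta$ is $\mathbf M\otimes_C\hat V_\beta$, for a $C$-bimodule $\hat V_\beta$. As a right module, $\hat V_\beta$ is projective of rank $d_\beta=\sum_{\mu|_{\mathfrak s}=\beta}m_V(\mu)$.*

**Proof:** Regard $\mathbf M$ as the Verma module over $A=C$. Then $\operatorname{gr}(\mathbf M\otimes V)$ corresponds to $(N_<\otimes A)\otimes V$. By (5) and induction on the length of monomials, this module is generated over $U^-\otimes A$ by $1\otimes V$.

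Let $u\in U^-$ be a nonconstant weight vector of nonnegative degree. It acts on $1\otimes v$ by a sum of terms $u'1\otimes u''v$, where $u''$ lies in the product of $U_J^-$ and the Cartan part. Each $u'$ is then nonconstant of nonnegative degree, so $u'1=0$. Hence $1\otimes V$ generates the module over $N_<\otimes A$.

It follows that the top weight space $\hat V_\beta$ of the layer at $\beta$ is generated by $d_\beta$ elements over $A$. The layer is a quotient of $\mathbf M\otimes_C\hat V_\beta$. For each weight space of $\mathbf M\otimes V$ this gives, locally, exactly as many generators as its rank. So there are no relations. $\blacksquare$

## 4. Coherent families of highest weights

**4.1 The generic point.**

**Lemma 4.1.** *There is a generic point $t\in T(\mathbb F)$ such that $\chi^\mu$ has central character $tq^{2\mu}$ for all $\mu\in\mathsf P$. Moreover,*
$$\hat V_\beta\otimes_{\chi^\mu}\mathbb F\cong\bigoplus_{\kappa|_{\mathfrak s}=\beta}(\chi^{\mu+\kappa})^{\oplus m_V(\kappa)}.\tag{6}$$

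**Proof:** For almost all $\nu$ we have $S_\nu\otimes V\cong\bigoplus_\kappa S_{\nu+\kappa}^{\oplus m_V(\kappa)}$, and $M(\chi_\nu)\to S_\nu$ is bijective down to any prescribed depth. This gives (6).

Let $t$ represent the central character of $\chi^0$. It is generic because $\chi^0$ is injective on $Z$. The partial quantum trace of the projection of $S_\nu\otimes V$ onto a nonzero summand reduces modulo $h$ to a ratio of dimensions, so it is nonzero. Now compare with (1), using the linear independence of distinct characters of $Z$. We find that the central characters of the $\chi^\kappa$, $\kappa\in\operatorname{wt}V$, are exactly the $tq^{2\kappa}$.

So $\chi^\mu$ has central character $tq^{2\varphi(\mu)}$ for a unique map $\varphi\colon\mathsf P\to\mathsf P$. The same argument applied to $\chi^\mu$ gives
$$\varphi(\mu+\operatorname{wt}V)=\varphi(\mu)+\operatorname{wt}V\qquad\text{for all }\mu,V.$$
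Hence $\varphi$ is bijective, and $\varphi^{-1}$ has the same property. Taking $V=V^\kappa$ shows that neither map increases distances. So $\varphi$ is an isometry fixing $0$, and is therefore linear.

The only weights of $V^\kappa$ of length $|\kappa|$ are those in $\mathsf W\kappa$. So $\varphi(\kappa)\in\mathsf W\kappa$ for every $\kappa$, and by linearity $\varphi\in\mathsf W$. Replacing $t$ by a conjugate makes $\varphi$ the identity. $\blacksquare$

**4.2 Parametrization by a torus.** Each coordinate $K_\lambda$ or $z_j$ of $\mathcal O$ corresponds to an element $\zeta$ of $\mathfrak s$, namely $\lambda$ or $\alpha_j$. We write it as $z^\zeta$.

**Theorem 4.2.** *There is an isogeny of tori $t\colon\tilde T\to T$ with the following properties. The $z^\zeta$ are units on $\tilde T$, and for some $n>0$,*
$$(z^\zeta)^{2n}/t^{n\zeta}\ \text{ is constant.}\tag{7}$$
*Each $\chi^\mu$ takes values in $\tilde{\mathcal O}=\mathbb K[\tilde T]\cdot\mathcal O$. For a $\mathbb K$-point $\lambda$ of $\tilde{\mathcal O}$, denote the value of $\chi^\mu$ at $\lambda$ by $\chi(\lambda+\mu)$, and its Verma module by $M(\lambda+\mu)$. Then:*

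1. *$\chi(\lambda+\mu)$ lies over $z(\lambda)q^\mu$ and has central character $t(\lambda+\mu):=t(\lambda)q^{2\mu}$.*
2. *Every highest weight over $\mathbb K$ equals $\chi(\lambda)$ for some $\lambda$.*
3. *$M(\lambda+\mu)\otimes V$ has a filtration with subquotients $M(\lambda+\mu+\kappa)$, each occurring $m_V(\kappa)$ times.*

**Proof:** Let $\mathbb E_\mu\subset\mathbb F$ be the field generated by $\mathbb K(t)$ and $\chi^\mu(C)$. It is finite over $\mathbb K(t)$. By (6), for $u\in C$ the element $\chi^{\mu+\kappa}(u)$ is an eigenvalue of an endomorphism of a finite projective module. So it is integral over $\chi^\mu(C)$.

The center separates the isotypic summands in (6). Taking a trace therefore expresses $\chi^{\mu+\kappa}(u)$ rationally in $\chi^\mu(C)$ and $tq^{2\mu}$, by a formula depending only on $u$ and $\kappa$. In particular all $\mathbb E_\mu$ are the same field $\mathbb E$.

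The pair $(\chi^\mu,tq^{2\mu})$ determines one of the finitely many maximal ideals of $\operatorname{Frac}C\otimes_{\operatorname{Frac}Z}\mathbb K(T)$. By the formula just mentioned, the ideal for $\mu+\kappa$ depends only on $\kappa$ and the ideal for $\mu$. So, for $\mu$ in a sublattice of finite index, there is an automorphism $a_\mu$ of $\mathbb E$ with $a_\mu\chi^0=\chi^\mu$ and $a_\mu t=tq^{2\mu}$.

Let $\tilde T$ be the normalization of $T$ in $\mathbb E$. Its branch locus is stable under a Zariski dense group of translations, so it is empty. Hence $\tilde T\to T$ is an isogeny of tori, and the $a_\mu$ form a dense group of translations of $\tilde T$. The function (7) is invariant under this group, so it is constant. Thus the $z^\zeta$ are units.

Consider the finitely many divisors of $\operatorname{Spec}\tilde{\mathcal O}$ along which $\chi^0(C)$ has poles. By the integrality noted above, the $a_\mu$ permute them. So there are none. As $\tilde{\mathcal O}$ is normal, it contains every $\chi^\mu(C)$.

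Part 1 is now clear. Since $\mathbb K[\tilde T]$ is integral over $Z$, the ring $\tilde{\mathcal O}$ is integral over $\chi^0(C)$, which gives part 2. Part 3 follows from Proposition 3.4 by specializing characteristic polynomials in (6). $\blacksquare$

**4.3 Nonresonant weights.** Let $\mathsf W_0$ be the stabilizer of $\xi$ in $\mathsf W$. It fixes $\mathfrak s$ pointwise. We call $\lambda$, and also $\chi(\lambda)$, *nonresonant* if
$$w\,t(\lambda)\notin t(\lambda)q^{2\mathsf P}\qquad\text{for all }1\ne w\in\mathsf W_0.$$
Write $\Lambda$ for the set of symbols $\lambda+\mu$, $\mu\in\mathsf P$. We say that $\kappa\in\mathsf P$ is *deep* if $(\kappa-w\kappa)(\xi)$ is sufficiently large for all $w\notin\mathsf W_0$. Deep weights exist, and a deep $\kappa$ has maximal degree in $V^\kappa$.

**Lemma 4.3.** *Let $\lambda$ be nonresonant.*

1. *For $x\in\Lambda$ and deep $\kappa$, every other element of $\Lambda$ with the central character of $x+\kappa$ has smaller degree.*
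2. *The highest weights $\chi(x)$, $x\in\Lambda$, are distinct.*
3. *For $x\in\Lambda$, every composition factor of $M(x)$ is $L(y)$ for some $y\in\Lambda$.*

**Proof:** Suppose $w\,t(x+\kappa)=t(x+\mu)$ with $w\neq1$. By nonresonance, $w\notin\mathsf W_0$. We have $\mu=w\kappa+\mu_w$ with $\mu_w$ independent of $\kappa$. This proves part 1.

Suppose $\chi(x)=\chi(x+\mu)$, and compare the top layers after tensoring with $V^\kappa$. By part 1, both $\kappa-\mu$ and $\kappa+\mu$ are weights of $V^\kappa$. Since $\kappa$ is extremal, $\mu=0$. This proves part 2.

For part 3, let $L(\chi(\lambda'))$ be a composition factor, and take $\kappa$ deep for $\lambda'$. The top weight space of $L(\chi(\lambda'))\otimes V^\kappa$ involves $\chi(\lambda'+\kappa)$. So $L(\lambda'+\kappa)$ is a subquotient of some $M(y)$ with $y\in\Lambda$. Then $t(y)=w\,t(\lambda'+\kappa)$ for some $w$, and $z(y)=z(\lambda'+\kappa)q^\beta$ with $\beta\ge0$.

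By (7), $\beta=(w\kappa-\kappa)|_{\mathfrak s}+\beta_w$, where $\beta_w$ is independent of $\kappa$ and vanishes for $w\in\mathsf W_0$. As $\kappa$ is deep, this forces $\beta=0$. Hence $\chi(\lambda'+\kappa)=\chi(y)$. Tensoring with $(V^\kappa)^*$ and applying Theorem 4.2(3) shows that $\chi(\lambda')\in\chi(\Lambda)$. $\blacksquare$

**4.4 The modules $S_\nu$ are nonresonant.** The next result is not used later. It shows that the main theorem covers the natural examples.

**Proposition 4.4.** *All $\chi_\nu$ lie in a single nonresonant family $\chi(\Lambda)$.*

**Proof:** The inclusion $\mathbb E\subset\mathbb F$ is represented by points $\lambda_\nu$ of $\tilde T$. Fix $V$ with a large set of weights. Choose $\nu$ such that $\chi(\lambda_\nu+\mu)=\chi_{\nu+\mu}$ for $\mu\in\operatorname{wt}V$, with distinct central characters. Put $t=t(\lambda_\nu)$. Reducing (1) modulo $h$ gives
$$\prod_{\alpha\in\Phi_K^+}\frac{(\alpha,\nu+\mu+\rho_K)}{(\alpha,\nu+\rho_K)}\equiv\prod_\gamma\frac{\gamma(t)q^{(\gamma,\mu)}-q^{-(\gamma,\mu)}}{\gamma(t)-1},$$
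where $\gamma$ runs over the positive roots of $\delta$. The leading coefficient of each factor on the right is an affine function of $(\gamma,\mu)$. As $\operatorname{wt}V$ is large, we obtain an identity of polynomials in $\mu$.

The group $\mathsf W_0$ is generated by the reflections in orthogonal roots $\gamma$ vanishing on $\mathfrak s$, and these belong to a simple system. If $\lambda_\nu$ were resonant, evaluation on a fundamental weight would give $\gamma(t)\in q^{\mathbb Q}$ for one of them. Its factor would be nonconstant, so $\gamma$ would be proportional to a root of $K$. This contradicts Lemma 2.1.

Finally, every $S_{\nu'}$ occurs in some $S_\nu\otimes V$, so Lemma 4.3(3) applies. $\blacksquare$

## 5. Deformed projective modules

Fix a nonresonant family $\Lambda$. Let $W_\Lambda$ be the group generated by the reflections $s\in\mathsf W$ with $s\,t(\lambda)\in t(\lambda)q^{2\mathsf Q}$. It acts on $\Lambda$ by $t(wx)=w\,t(x)$. No reflection of $W_\Lambda$ fixes $\xi$, so $\xi$ defines positive roots $\alpha_s$ and a Coxeter structure on $W_\Lambda$.

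**5.1 Projective covers.** Let $R$ be the completed local ring of $\tilde T$ at $\lambda$. It is a power series ring in a coordinate $u\in\mathfrak c$. Each $x\in\Lambda$ gives a highest weight with values in $R$, whose central character is $t(x)\exp u$. Let $A$ be either $R$ or its completion at a prime $\mathfrak p$ of height one. Write $M_A(x)$ for the resulting Verma modules.

By (6) and Lemma 4.3(2), the layers of $M_A(x)\otimes V$ are direct sums of Verma modules. We say that this module has a *Verma flag*. Layers are functorial, so direct summands have Verma flags too. Over the fraction field, these modules are direct sums of Verma modules, and different $x$ have different central characters.

Let $\mathcal C_A$ be the category of subquotients of finite sums of modules $M_A(x)\otimes V$. Its objects decompose according to central characters modulo the maximal ideal of $A$. This divides $\Lambda$ into *classes*.

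Suppose $x$ has larger degree than every other element of its class. Then $\operatorname{Hom}(M_A(x),N)$ is the $x$-weight space of the corresponding summand of $N$. Indeed, $C$ acts on this space by $\chi(x)$: this holds generically for the modules $M_A(y)\otimes V$, and it passes to subquotients. So $M_A(x)$ is projective.

By Lemma 4.3(1), the module $M_A(x+\kappa)\otimes(V^\kappa)^*$ is therefore projective for deep $\kappa$. It maps onto $M_A(x)$, so it has a summand $P_A(x)$ that is a projective cover of $L(x)$. If $N\in\mathcal C_A$ has a Verma flag, then $\operatorname{Hom}(P_A(x),N)$ is a summand of a weight space of $N\otimes V^\kappa$. So it is free over $A$ and commutes with base change. Computing its rank over the fraction field and over the residue field gives
$$(P_A(x):M_A(y))=[M(y):L(x)],\tag{8}$$
where the right side is taken over the residue field of $A$.

**5.2 Codimension one.**

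**Proposition 5.2.** *Let $A$ be the completion of $R$ at $\mathfrak p$.*

1. *Distinct $x,y$ in the same $\mathsf Q$-coset lie in one class if and only if $y=sx$ and $\mathfrak p=(\alpha_s)$ for a reflection $s\in W_\Lambda$. The class is then a pair $x^+>x^-$.*
2. *For such a pair, $M_A(x^+)$ is projective and $(P_A(x^-):M_A(x^+))\ge1$. Moreover, the values of some $f\in Z$ on $M_A(x^+)$ and $M_A(x^-)$ differ by a uniformizer.*

**Proof:** Suppose $w(t(x)\exp u)\equiv t(y)\exp u$ modulo $\mathfrak p$. Then $w\,t(x)=t(y)$ and $wu\equiv u$. So either $w=1$, or $w$ is the reflection whose hyperplane is defined by $\mathfrak p$. This proves part 1.

It also shows that $t(x^+)\exp u$ has trivial stabilizer modulo $\mathfrak p$. So $T\to T/\mathsf W$ is étale at this point. The two central characters are $t(x^+)\exp u$ and $t(x^+)\exp su$, and hence $f$ exists. The projectivity of $M_A(x^+)$ was shown in 5.1.

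Suppose that $(P_A(x^-):M_A(x^+))=0$. Then both Verma modules are projective, so every Verma flag in this class splits. Assume that $s$ fixes some $x_1\in\Lambda$, and choose $V$ with the weight $\mu=x^+-x_1$. The projection of $M_A(x_1)\otimes V$ onto its summands $M_A(x^+)$ is defined over $A$, so its partial quantum trace lies in $A$. Over the fraction field this projection is given by a central element. By (1), its partial trace is
$$m_V(\mu)\,\frac{\delta(t(x^+)\exp u)}{\delta(t(x_1)\exp u)}.$$
The numerator is a unit and the denominator lies in $\mathfrak p$, a contradiction.

It remains to find $x_1$. The difference $x-sx$ is an integer multiple of a generator $\alpha$ of $\mathsf Q\cap\mathbb R\alpha_s$. So $x_1$ exists provided that $\mu-s\mu=\alpha$ for some $\mu\in\mathsf P$. By 1.1 this fails only for the short roots in the case $(\mathfrak{sl}_{2n+1},\mathfrak{so}_{2n+1})$. That case is settled by (8) and the next lemma. $\blacksquare$

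**5.3 The remaining case.**

**Lemma 5.3.** *Let $\mathfrak k=\mathfrak{so}_{2n+1}\subset\mathfrak{sl}_{2n+1}$, and let $s$ be the reflection in a short root $\varepsilon_a$. Then $L(x^-)$ is a composition factor of $M(x^+)$ over the residue field at $(\alpha_s)$.*

**Proof:** Here $\mathfrak s=\mathfrak c$ and $C=\mathcal O$, with coordinates $z_1,\dots,z_n$. By (7), the coordinate $t_a$ of $T$ is a constant multiple of $z_a^2$. Every composition factor of $M(x^+)$ has its highest weight in $\Lambda$, so by Proposition 5.2(1) it suffices to prove reducibility.

The $h$-adic form of $B$ is a flat deformation of $U(\mathfrak k)$. By Whitehead's lemma it is isomorphic to $U(\mathfrak k)[[h]]$. Conjugating order by order, we may assume that the commuting elements $B_j$ lie in $U(\mathfrak k)^{\mathfrak c}[[h]]$.

On a classical highest weight vector of weight $\nu$, they act by power series whose coefficients are polynomial in $\nu$. For $\nu\in\mathsf P^+$ these series are given by $z=q^\nu$, because $S_\nu$ is the only deformation of the simple $\mathfrak k$-module. So the same holds for all $\nu\in\mathfrak c^*$. For adjacent nodes we have
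$$B_j^2B_i-(q+q^{-1})B_jB_iB_j+B_iB_j^2=B_i,$$
and hence such a vector generates a weight module. Therefore $\operatorname{ch}L(q^\nu)$ is at most the character of the simple $\mathfrak k$-module of highest weight $\nu$.

Let $\rho_a$ be the $a$-th coordinate of $\rho_K$, and let $k>0$ be an integer. The classical Verma module is reducible at depth $k\varepsilon_a$ when $2(\nu_a+\rho_a)=k$. By Zariski density and the automorphism $B_j\mapsto-B_j$, the module $M(z)$ is reducible on both hypersurfaces $z_a=\pm q^{k/2-\rho_a}$.

Comparing central characters shows that $t_a^2=q^{2k'}$ on them, for an integer $0<k'\le k$. The case $k=1$ gives $t_a^2=z_a^4q^{4\rho_a}$ identically. Now write $x^+-x^-=k\varepsilon_a$. Modulo $\alpha_s$ we then have $t_a^2=q^{2k}$, so $z_a^2=\pm q^{k-2\rho_a}$. The minus sign is excluded by the definition of $\mathcal O$. So $x^+$ lies on one of the two hypersurfaces. $\blacksquare$

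## 6. The character formula

**6.1 The antidominant projective.** Write $P(x)=P_R(x)$. Its Verma flag lies in a single $\mathsf Q$-coset. The free $R$-module $\operatorname{End}P(x)$ is the intersection of its localizations in height one. By Proposition 5.2(1), it therefore contains the generic projection onto any $W_\Lambda$-orbit. As $P(x)$ is indecomposable, its flag lies in $W_\Lambda x$. By (8) and Lemma 4.3(3), all composition factors of $M(y)$ lie in $W_\Lambda y$.

Fix an orbit $\Omega$, with lowest element $x_0$. Then $M(x_0)$ is simple. Choose a total order on $\Omega$ refining the order by degree. Put
$$\mathcal Z=\{(a_x)\in R^\Omega\mid a_x\equiv a_{sx}\bmod\alpha_s\text{ for all reflections }s\in W_\Lambda\}.$$
Let $N$ be a $\mathcal Z$-module that is free of finite rank over $R$. Over the fraction field it splits into components indexed by $\Omega$. For $\Omega'\subseteq\Omega$, let $N^{\Omega'}$ be the image of $N$ in the sum of the components in $\Omega'$. Call $N$ *special* if the following hold.

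- (a) $N^{\Omega'}$ is free whenever $\Omega'$ is a single point or an initial segment.
- (b) At each prime $\mathfrak p$ of height one, the completion of $N$ is a direct sum of modules of two kinds. The first has rank one and is supported at a point that is not the lower member of a pair. The second is $\{(a,b)\mid a\equiv b\bmod\mathfrak p\}$, supported at a pair.
- (c) $\operatorname{End}_{\mathcal Z}N$ is local.

**Proposition 6.1.** *We have $\operatorname{End}P(x_0)=\mathcal Z$. Put $\mathbb V=\operatorname{Hom}(P(x_0),-)$. Then $\mathbb VP(x)$ is special, and its component at $y$ has rank $[M(y):L(x)]$.*

**Proof:** Put $n_y=(P(x_0):M_R(y))$. By (8) and Proposition 3.3, $n_y\le1$. At $\mathfrak p=(\alpha_s)$, the part of $P(x_0)$ belonging to a pair is a sum of copies of $M_A(y^+)$ and $P_A(y^-)$. So Proposition 5.2 gives $n_{y^+}\ge n_{y^-}$. Every $y$ is reached from $x_0$ by an increasing chain of reflections, and hence all $n_y$ equal $1$.

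It follows that each $P_A(y^-)$ has a flag of length two and is the whole part of $P(x_0)$ belonging to its pair. Its endomorphism ring is a local subring of $A\times A$ containing the element $f$ of Proposition 5.2. So it is $\{(a,b)\mid a\equiv b\bmod\mathfrak p\}$. Intersecting over all $\mathfrak p$ gives $\operatorname{End}P(x_0)=\mathcal Z$. Condition (b) follows from this local description. Each $\mathbb VM_R(y)$ is free of rank one, so (8) gives the ranks.

The functor $\mathbb V$ is fully faithful on projectives. Both Hom modules are reflexive, so this can be checked in height one. There it is clear, except for maps $M_A(y^+)\to P_A(y^-)$. These are generated on both sides by the inclusion in the Verma flag. This proves (c).

For an initial segment, (a) follows by applying the exact functor $\mathbb V$ to the corresponding quotient in the Verma flag of $P(x)$.

For a single point $y$, take a basis $f_1,\dots,f_n$ of $\operatorname{Hom}(P(x),M_R(y))$. Modulo the maximal ideal, a nontrivial linear combination of the $f_i$ has a nonzero image $S\subseteq M(y)$. The Verma module $L(x_0)$ occurs in $M(y)$, but by Proposition 3.3 not in $M(y)/S$. So $\mathbb VS\ne0$. Hence the maps $\mathbb Vf_i$ are linearly independent modulo the maximal ideal. They define a surjection $\mathbb VP(x)\to R^n$, which identifies $(\mathbb VP(x))^{\{y\}}$ with $R^n$. $\blacksquare$

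**6.2 Uniqueness of special modules.** The following argument is the uniqueness proof for Braden–MacPherson sheaves [BM, Fi], in the form needed here.

**Lemma 6.2.** *Let $N$ and $\bar N$ be special. Suppose that both have lowest nonzero component at $x$, of rank one. Then $N\cong\bar N$.*

**Proof:** We extend an isomorphism $N^{\{x\}}\to\bar N^{\{x\}}$ along initial segments. Suppose that $f\colon N^{\Omega'}\to\bar N^{\Omega'}$ has been constructed. Let $y$ be the next element, and put $\Omega''=\Omega'\cup\{y\}$. Define
$$H=\{n\in N^{\Omega'}\mid(n,0)\in N^{\Omega''}\},$$
and define $\bar H$ likewise. Then $N^{\Omega''}$ is the fiber product of $N^{\Omega'}$ and $N^{\{y\}}$ over their common quotient $N^{\Omega'}/H$.

By (a), membership in $H$ can be tested in height one. By (b), there is no condition at $\mathfrak p$ unless $y$ is the upper member of a pair. In that case the condition is that the $y^-$-component of $n$ is divisible by $\mathfrak p$ in $N^{\{y^-\}}$. The same description holds for $\bar H$, so $f(H)\subseteq\bar H$.

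Since $N^{\{y\}}$ is free, the resulting map $N^{\{y\}}\to\bar N^{\Omega'}/\bar H$ lifts to $\bar N^{\{y\}}$. This extends $f$ to $\Omega''$.

We thus obtain maps $N\to\bar N$ and $\bar N\to N$ that are mutually inverse on the components at $x$. By (c), both composites are automorphisms. $\blacksquare$

**6.3 Kazhdan–Lusztig multiplicities.**

**Theorem 6.3.** *Let $\Lambda$ be nonresonant. Let $\lambda\in\Lambda$ be the highest element of its $W_\Lambda$-orbit, with stabilizer $W_\lambda$. For $y\in W_\Lambda$, all composition factors of $M(y\lambda)$ have the form $L(x\lambda)$ with $x\in W_\Lambda$. If $x$ is the longest element of $xW_\lambda$, then*
$$[M(y\lambda):L(x\lambda)]=P_{y,x}(1),$$
*where $P_{y,x}$ is the Kazhdan–Lusztig polynomial of $W_\Lambda$. With $w_\Lambda$ the longest element of $W_\Lambda$, and weights measured from $\lambda$,*
$$\operatorname{ch}L(x\lambda)=\frac{\sum_{y\ge x}(-1)^{\ell(y)-\ell(x)}P_{w_\Lambda y,\,w_\Lambda x}(1)\,e^{(y\lambda-\lambda)|_{\mathfrak s}}}{\prod_{\alpha\in\Phi_K^+}(1-e^{-\alpha|_{\mathfrak s}})}.$$

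**Proof:** The first assertion was proved in 6.1. Choose a reductive Lie algebra over $\mathbb K$ with Cartan subalgebra $\mathfrak c\otimes\mathbb K$ and Weyl group $W_\Lambda$. Take an integral block of its category $\mathcal O$ with stabilizer $W_\lambda$. Its Verma modules are indexed by $\Omega=W_\Lambda\lambda$, and our total order refines the linkage order.

The deformation of this block over $R$ has all the properties used in 6.1 [So, Fi]. Projectives have Verma flags in the given order, reciprocity (8) holds, and the blocks in height one are as in Proposition 5.2. Also, each Verma module contains the antidominant simple module exactly once, as its socle. So Proposition 6.1 holds for this block, with the same ring $\mathcal Z$.

In both settings, the special module attached to $x\lambda$ has lowest component at $x\lambda$, of rank one. By Lemma 6.2 the two modules are isomorphic. Hence the multiplicities for $B$ equal those in the classical block. Both formulas now follow from the Kazhdan–Lusztig theorem [BB, BrK] and Theorem 3.2. $\blacksquare$

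In particular, a nonresonant Verma module is simple exactly when its highest weight is the lowest element of its $W_\Lambda$-orbit.

## Appendix: Commonly used notation

| Section | Symbol | Meaning |
|---|---|---|
| 1.1 | $\mathfrak c$, $\mathsf P$, $\mathsf Q$, $\mathsf W$ | Cartan subalgebra of $\mathfrak k$, images of $P$ and $Q$, the group $W^\sigma$ |
| 1.3 | $S_\nu$ | simple $B$-constituents of $U$-modules |
| 1.4 | $T$, $\delta$ | torus of central characters, Weyl denominator |
| 2.1 | $J$, $\mathfrak s$, $\xi$ | orthogonal split nodes, toral subalgebra, regular element |
| 2.2 | $\Gamma$, $\mathcal O$ | quantization of $\mathfrak s$, ring of weights |
| 3.1 | $\mathbf M$, $C$ | universal Verma module, Cartan subquotient |
| 4.3 | $\Lambda$, $\mathsf W_0$ | coherent family, stabilizer of $\xi$ |
| 5 | $W_\Lambda$, $R$ | integral Weyl group, deformation ring |
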